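# Tameness and Zariski density for convex projective manifolds of finite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every properly convex real projective manifold of finite volume is the interior of a compact manifold with boundary. Strict convexity is not assumed. For indecomposable domains we also prove a lower volume bound depending only on the dimension, uniqueness of the invariant convex domain, and Zariski density of the holonomy unless the domain is homogeneous. The last statement answers a question of Marquis. The proofs extend the radial flow that Ballas, Cooper and Leitner used to study generalized cusps.

## 1. Introduction

Let $V=\mathbb R^{n+1}$ with $n\ge2$. Let $C\subset V$ be a nonempty open convex cone whose closure contains no line, and put $\Omega=\mathbb P(C)$. The group
$$\operatorname{Aut}(\Omega)=\{g\in \mathrm{GL}(V): gC=C,\ |\det g|=1\}$$
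acts properly on $\Omega$. It preserves the Hilbert metric $d_\Omega$ and its Busemann volume. A discrete subgroup $\Gamma$, possibly with torsion, *quasi-divides* $\Omega$ if $\Gamma\backslash\Omega$ has finite volume. We call $\Omega$ *decomposable* if $\overline C=(\overline C\cap V_1)+(\overline C\cap V_2)$ for a nontrivial splitting $V=V_1\oplus V_2$.

### Previous results

*Topological finiteness.* Finite-volume quotients were known to have finite topological type in dimension two [M1], for strictly convex $\Omega$ [CLT, CM], and for symmetric $\Omega$, where $\Gamma$ is a lattice (see [BGS]). Fléchelles and Hwang [FH] characterized the Coxeter polytopes of finite volume. To my knowledge, even finite generation of $\Gamma$ was unknown in general for every $n\ge3$. The analogous statement for smooth Riemannian manifolds with curvature in $[-1,0]$ is false [Gr].

*Volume.* Uniform lower bounds were known for strictly convex manifolds [CLT] and for irreducible symmetric domains [KM]. Decomposable domains can have quotients of arbitrarily small volume [CLT].

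*Holonomy.* Suppose $\Omega$ is indecomposable and $\Gamma\backslash\Omega$ is compact. Then $\Gamma$ is strongly irreducible [Ve], preserves no other properly convex domain [Ve, B1], and is Zariski dense unless $\Omega$ is homogeneous [B2]. In finite volume, such results were known for strictly convex domains [CM] and for reflection groups [M3, ADLM, FH]. Zariski density in general is Open Question 4 of Marquis's survey [M2]. Uniqueness of the domain is recorded as open in [FH, §1].

### New results

In all three theorems, $\Gamma$ quasi-divides $\Omega$.

**Theorem A (tameness).** *There is a closed, $\Gamma$-invariant, smooth $n$-dimensional submanifold with boundary $\Omega_0\subset\Omega$ such that $\Gamma\backslash\Omega_0$ is compact and $\Omega\setminus\operatorname{int}\Omega_0$ is equivariantly diffeomorphic to $\partial\Omega_0\times[0,\infty)$. In particular, $\Gamma$ is finitely presented. If $\Gamma$ is torsion-free, then $\Gamma\backslash\Omega$ is diffeomorphic to the interior of a compact manifold with boundary.*

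**Theorem B (Kazhdan–Margulis theorem).** *There are constants $N_n,c_n>0$, depending only on $n$, with the following property. If $\Omega$ is indecomposable, then some $x\in\Omega$ satisfies*
$$\#\{\gamma\in\Gamma:d_\Omega(x,\gamma x)\le2\}\le N_n,$$
*and $\operatorname{vol}(\Gamma\backslash\Omega)\ge c_n$.*

**Theorem C (holonomy).** *Suppose $\Omega$ is indecomposable.*

1. *Every finite-index subgroup of $\Gamma$ acts irreducibly on $V$.*
2. *$\Omega$ is the only nonempty $\Gamma$-invariant properly convex open subset of $\mathbb P(V)$.*
3. *Either $\Omega$ is homogeneous, or the Zariski closure of $\Gamma$ contains $\mathrm{SL}(V)$.*

Theorem B appears to be new even for closed manifolds.

### Method

A generalized cusp in [BCL] carries a *radial flow*. This is a linear one-parameter group that centralizes the holonomy and, in one time direction, maps the domain into itself. The flow time to the boundary is a *horofunction*, and together they give the cusp a product structure.

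A general end of finite volume is not a generalized cusp, as the action of $\mathrm{SL}_3(\mathbb Z)$ on positive definite forms shows. We therefore attach a flow to each short element $\gamma$ separately:
$$e^{t\gamma}=\sum_{k\ge0}\frac{t^k\gamma^k}{k!}.$$
We exponentiate the matrix $\gamma$ itself, not its logarithm. This flow commutes with the centralizer of $\gamma$ and maps $C$ into itself for $t\ge0$. Summing a bounded function of the resulting horofunctions gives the exhaustion used for Theorems A and B. For Theorem C(2) and (3), we apply Poincaré recurrence along radial flow lines.

Summing over short elements and inducting over singular subspaces are ideas from [BGS] and [Ge]. The cones $K_\gamma$ below are modelled on the flats of [IZ]. Step 1 of §8 follows the approach of [B2].

## 2. Preliminaries

Write $v\le w$ if $w-v\in\overline C$. Each $x\in C$ defines a norm
$$\|v\|_x=\min\{t\ge0:-tx\le v\le tx\}.$$
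We use the same notation for its operator norm. An endomorphism $B$ is *positive* if $B\overline C\subset\overline C$, and then $\|B\|_x=\|Bx\|_x$. We identify scale-invariant functions on $C$ with functions on $\Omega$. The Hilbert metric is $d_\Omega(x,y)=\frac12\log(\|y\|_x\|x\|_y)$. Its closed balls are compact.

For $\gamma\in\Gamma$ put
$$\ell_\gamma(x)=\log\max(\|\gamma\|_x,\|\gamma^{-1}\|_x).$$
Thus $\ell_\gamma(x)\le r$ means $e^{-r}x\le\gamma x\le e^rx$, and $\ell_\gamma(x)<r$ means $(e^r-\gamma^{\pm1})x\in C$ for both signs. Since $|\det\gamma|=1$, both operator norms are at least $1$. Hence
$$d_\Omega(x,\gamma x)\le\ell_\gamma(x)\le2d_\Omega(x,\gamma x).$$
If $B$ is positive, invertible, and commutes with $\gamma$, applying $B$ to the defining inequalities gives
$$\ell_\gamma(Bx)\le\ell_\gamma(x).\tag{2.1}$$

**Measures.** Let $C^*\subset V^*$ be the open dual cone, and let
$$\varphi(x)=\int_{C^*}e^{-\xi(x)}\,d\xi .$$
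The measure $\varphi\,dx$ is invariant under all linear automorphisms of $C$, including scalars. Let $\mu_\Omega$ be its pushforward from $2^{\mathbb Z}\backslash C$ to $\Omega$.

If $B\in\mathrm{GL}(V)$ and $BC\subsetneq C$, then
$$|\det B|\,\varphi(Bx)=\int_{B^*C^*}e^{-\xi(x)}\,d\xi<\varphi(x).$$
Consequently
$$\mu_\Omega(BE)<\mu_\Omega(E)\quad\text{whenever }0<\mu_\Omega(E)<\infty.\tag{2.2}$$

Benzécri's theorem [Bz] says that pointed properly convex domains form a compact space modulo $\mathrm{PGL}(V)$. It has two standard consequences. Hilbert balls of radius $1$ have volume at least some $v_n>0$, and $\mu_\Omega$ is comparable to the Busemann volume.

Put $\widehat\Gamma=2^{\mathbb Z}\Gamma$. Then $\Gamma$ quasi-divides $\Omega$ if and only if
$$e^{-\xi(x)}\,dx\,d\xi\ \text{ has finite mass on }\ \widehat\Gamma\backslash(C\times C^*).\tag{2.3}$$
This condition is symmetric in $C$ and $C^*$, so the dual action also has finite covolume.

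**Constants.** By the Zassenhaus–Kazhdan–Margulis theorem [Ra, Theorem 8.16], a Lie group has an identity neighbourhood whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup. Norms on $V$ form a compact family up to linear isomorphism. So there is $\delta=\delta(n)\in(0,1/64)$ such that, for every $x\in C$, the set $\{\gamma\in\Gamma:\|\gamma-1\|_x\le\delta\}$ lies in a connected nilpotent subgroup of $\mathrm{GL}(V)$.

Choose $\varepsilon=\varepsilon(n)\in(0,1/4)$ such that, for every norm on $V$,
$$\|g\|\le e^\varepsilon\ \text{ and }\ \operatorname{spec}(g)\subset\{|\zeta-1|<\varepsilon/2\}\quad\Longrightarrow\quad\|g-1\|\le\delta.\tag{2.4}$$
If no such $\varepsilon$ existed, a limit would give a unipotent $g\ne1$ with $\|g\|\le1$ for some norm. This is impossible, since the powers of $g$ are unbounded.

## 3. Flows and horofunctions of short elements

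From now on $\Gamma$ quasi-divides $\Omega$. Let $\Sigma$ be the set of $\gamma\in\Gamma\setminus\{1\}$ all of whose complex eigenvalues satisfy $|\zeta-1|<\varepsilon/2$. These eigenvalues satisfy $e^{-\varepsilon}<|\zeta|<e^\varepsilon$. Put
$$S(x)=\{\gamma\in\Sigma:\ell_\gamma(x)<\varepsilon\},\qquad \overline S(x)=\{\gamma\in\Sigma:\ell_\gamma(x)\le\varepsilon\}.$$
By properness, the union of the sets $\overline S(x)$ over a compact set of points $x$ is finite. For $y$ near $x$ we therefore have
$$S(x)\subset S(y)\subset\overline S(y)\subset\overline S(x).\tag{3.1}$$
Call $x$ *clean* if $\ell_u(x)>\varepsilon/2$ for every unipotent $u\in\Gamma\setminus\{1\}$. This is an open, $\Gamma$-invariant condition.

**Lemma 1.** *The commutator $c$ of two elements of $\overline S(x)$ is unipotent and satisfies $\ell_c(x)\le\varepsilon/4$. If $x$ is clean, the elements of $\overline S(x)$ commute. If $x$ is not clean, $S(x)$ contains a unipotent element commuting with all of $\overline S(x)$.*

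*Proof.* By (2.4), $\overline S(x)$ lies in a connected nilpotent group. By Lie's theorem, commutators in that group are unipotent. For $g,h\in\overline S(x)$ and $c=g^{-1}h^{-1}gh$,
$$(c-1)x=g^{-1}h^{-1}\big((g-1)(h-1)-(h-1)(g-1)\big)x.$$
The vectors $(g-1)x$ and $(h-1)x$ have norm at most $e^\varepsilon-1\le2\varepsilon$. Thus $\|(c-1)x\|_x\le 4e^{2\varepsilon}\delta\varepsilon\le\varepsilon/8$, which gives $\ell_c(x)\le\varepsilon/4$. If $x$ is clean, this forces $c=1$.

If $x$ is not clean, start with a unipotent $u\in S(x)$. Whenever $u$ fails to commute with some $g\in\overline S(x)$, replace $u$ by $[u,g]$. This is again a unipotent element of $S(x)$, and the process stops by nilpotency. ∎

For $\gamma\in\Sigma$ define $U_\gamma=\{x\in C:\ell_\gamma(x)<\varepsilon\}$ and the *horofunction*
$$\tau_\gamma(x)=\sup\{t\ge0:e^{-t\gamma}x\in U_\gamma\}\in[0,\infty],\qquad x\in C,$$
where $\sup\emptyset=0$. Also define
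$$K_\gamma=\sum_{\zeta>0}\big(\overline C\cap\ker(\gamma-\zeta)\big),\qquad W_\gamma=\operatorname{span}K_\gamma.$$

**Lemma 2.** *Let $\gamma\in\Sigma$ and $x\in C$.*

(a) *If $\ell_\gamma(x)\le\varepsilon$, then $e^{t\gamma}x\in U_\gamma$ for all $t>0$.*

(b) *The function $\tau_\gamma$ is continuous and is positive exactly on $U_\gamma$. On $U_\gamma$ it satisfies $\tau_\gamma(e^{t\gamma}x)=\tau_\gamma(x)+t$ for $t\ge0$. If $0<\tau_\gamma(x)<\infty$, then $y=e^{-\tau_\gamma(x)\gamma}x$ lies in $C$ and $\ell_\gamma(y)=\varepsilon$.*

(c) *If $B$ is positive, invertible, and commutes with $\gamma$, then $\tau_\gamma(Bx)\ge\tau_\gamma(x)$.*

(d) *$\tau_\gamma(x)=\infty$ if and only if $x\in K_\gamma$. This never happens if $\gamma$ is unipotent.*

*Proof.* (a) Fix a sign and put $q=(e^\varepsilon-\gamma^{\pm1})x\in\overline C$. We must show that $e^{t\gamma}q\in C$. Otherwise some nonzero $\xi\in\overline{C^*}$ vanishes on $e^{t\gamma}q$. All terms $\xi(\gamma^kq)$ of the exponential series are nonnegative, so they all vanish. The operator $e^\varepsilon-\gamma^{\pm1}$ is invertible, and its inverse is a polynomial in $\gamma$. Hence $\xi(x)=0$, contradicting $x\in C$.

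(b) By (a) and openness of $U_\gamma$, we have $\{\tau_\gamma>t\}=e^{t\gamma}U_\gamma$ for $t\ge0$. This set is open.

Suppose $\tau_\gamma(x)\ge t>0$ and put $y=e^{-t\gamma}x$. Then $y$ is a limit of points of $U_\gamma$, so $y\ge0$ and $\gamma y\le e^\varepsilon y$. Therefore
$$x=e^{t\gamma}y\le\exp(te^\varepsilon)\,y,$$
which gives $y\in C$, and then $\ell_\gamma(y)\le\varepsilon$. Together with (a), this shows $\{\tau_\gamma\ge t\}=C\cap e^{t\gamma}\overline{U_\gamma}$, which is closed in $C$. The assertions follow from these two descriptions.

(c) By (2.1), $BU_\gamma\subset U_\gamma$, and $B$ commutes with $e^{-t\gamma}$.

(d) The flow multiplies each summand of $K_\gamma$ by a positive scalar, so it preserves $C\cap K_\gamma$ for all real times. This set lies in $U_\gamma$ by the bounds on the eigenvalues. Hence $\tau_\gamma=\infty$ there.

Conversely, suppose $\tau_\gamma(x)=\infty$. For $\xi\in\overline{C^*}$ put $h(t)=\xi(e^{-t\gamma}x)$. Then
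$$(-1)^kh^{(k)}(t)=\xi(\gamma^ke^{-t\gamma}x)\ge0\qquad(k\ge0,\ t\ge0).$$
By Bernstein's theorem on completely monotone functions, $h(t)=\int e^{-ts}\,d\nu(s)$ for a finite positive measure $\nu$ on $[0,\infty)$. Let $p$ be the characteristic polynomial of $\gamma$. Applying $p(-d/dt)^2$ gives $\int p(s)^2e^{-ts}\,d\nu(s)=0$ for $t>0$. So $\nu$ is supported on the positive eigenvalues of $\gamma$.

Since $\overline{C^*}$ spans $V^*$, we can write $e^{-t\gamma}x=\sum_{\zeta>0}e^{-t\zeta}x_\zeta$, where $\xi(x_\zeta)\ge0$ for all $\xi\in\overline{C^*}$. Thus $x_\zeta\in\overline C$. Differentiating gives $\gamma x_\zeta=\zeta x_\zeta$, so $x\in K_\gamma$.

Finally, if $\gamma$ is unipotent and $x\in C\cap K_\gamma$, then $\gamma x=x$. So $\gamma$ is an isometry of $\|\cdot\|_x$, which forces $\gamma=1$. ∎

Define a continuous $\Gamma$-invariant function on $\Omega$ by
$$F(x)=\sum_{\gamma\in\Sigma}\frac{\tau_\gamma(x)}{1+\tau_\gamma(x)},$$
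where a term with $\tau_\gamma(x)=\infty$ equals $1$. The sum is locally finite, and $0\le F(x)\le\#S(x)$.

**Lemma 3.** *There is $N_n$ such that, for every $x$,*
$$\#\{\gamma\in\Gamma:d_\Omega(x,\gamma x)\le2\}\le N_n(1+2F(x)).$$
*The unit ball about the image of $x$ in $\Gamma\backslash\Omega$ has volume at least $v_n/(N_n(1+2F(x)))$. Each set $\{F\le m\}\subset\Omega$ is compact modulo $\Gamma$.*

*Proof.* Suppose $\gamma\ne1$ and $\|\gamma-1\|_x\le\varepsilon/10$. Then $\gamma\in\Sigma$. The point $y=e^{1-\gamma}x$ satisfies $x/2\le y\le2x$, so $\|(\gamma-1)y\|_y\le4\varepsilon/10$. Hence $y\in U_\gamma$ and $\tau_\gamma(x)\ge1$. Counting the identity, at most $1+2F(x)$ elements of $\Gamma$ satisfy $\|\gamma-1\|_x\le\varepsilon/10$.

If $d_\Omega(x,\gamma x)\le2$, then $\|\gamma^{\pm1}\|_x\le e^4$. Cover the ball of radius $e^4$ in $\operatorname{End}(V)$ by $N_n$ sets of diameter at most $e^{-4}\varepsilon/10$, with $N_n$ independent of the norm. Two such elements $g,h$ in the same set satisfy $\|g^{-1}h-1\|_x\le\varepsilon/10$. This proves the count.

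The count bounds the multiplicity with which the unit ball about $x$ projects to the quotient, which gives the volume estimate. Since the total volume is finite, $\Gamma\backslash\{F\le m\}$ contains no infinite $2$-separated set. It is therefore bounded, and it is closed. ∎

Call $x$ *critical* if $\tau_\gamma(x)=\infty$ for every $\gamma\in S(x)$. This includes the case $S(x)=\emptyset$. Critical points are clean by Lemma 2(d).

**Lemma 4.** *If $x$ is not critical, there are $z\in S(x)$, $c>0$, and a neighbourhood of $x$ in $\Omega$ in which $F$ increases at rate at least $c$ along the flow $e^{tz}$.*

*Proof.* By Lemmas 1 and 2(d), whether or not $x$ is clean, some $z\in S(x)$ commutes with $\overline S(x)$ and has $\tau_z(x)<\infty$. Near $x$, only elements of $\overline S(x)$ contribute to $F$. Their terms are nondecreasing along $e^{tz}$ by Lemma 2(c). The term of $z$ increases at rate $(1+\tau_z)^{-2}$ by Lemma 2(b). ∎

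## 4. The critical set is bounded modulo $\Gamma$

We first show that flowing backwards from a clean point creates no new short elements.

**Lemma 5.** *Let $x$ be clean, let $\gamma\in S(x)$, and let $t$ be a real number with $0\le t\le\tau_\gamma(x)$. Then $x_t=e^{-t\gamma}x$ is clean, and $\tau_g(x_t)\le\tau_g(x)$ for every $g\in\Sigma$. In particular, $S(x_t)\subset S(x)$.*

*Proof.* By Lemma 2, $x_s\in C$ and $\gamma\in\overline S(x_s)$ for $0\le s\le t$. Suppose there is a first $s>0$ at which $x_s$ is not clean. By continuity, $\ell_u(x_s)\ge\varepsilon/2$ for all nontrivial unipotents $u\in\Gamma$, with equality for some $u$. The commutator estimate of Lemma 1 shows that this $u$ commutes with $\gamma$. Then (2.1) gives $\ell_u(x)\le\varepsilon/2$, a contradiction.

Thus $x_t$ is clean. If $\tau_g(x_t)>0$, then $g\in S(x_t)$, so $g$ commutes with $\gamma$. Now apply Lemma 2(c) to $g$ with $B=e^{t\gamma}$. ∎

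The next lemma plays the role that real analyticity plays in [BGS].

**Lemma 6.** *If $x$ is critical and $\gamma\in S(x)$, then $C\cap W_\gamma\subset K_\gamma$.*

*Proof.* Put $W=W_\gamma$, $C_W=C\cap W$ and $\Omega_W=\mathbb P(C_W)$. We may assume $\dim W\ge2$. The centralizer $Z$ of $\gamma$ in $\Gamma$ preserves $K_\gamma$ and acts properly on $\Omega_W$. Let $m=\#\overline S(x)$ and
$$O=\mathbb P\{y\in C\cap K_\gamma:\ y\text{ is clean and }\#S(y)\le m\}.$$
This is a $Z$-invariant Borel set. It contains a neighbourhood of $[x]$ in $\mathbb P(K_\gamma)$. Since $K_\gamma$ is convex and spans $W$, the set $O$ has positive $\mu_{\Omega_W}$-measure.

We claim that $Z\backslash O$ has finite measure. By Lemma 3, $O\subset\Gamma L$ for some compact $L\subset\Omega$. If $gL$ meets $O$, then $g^{-1}\gamma g$ belongs to the finite set $\bigcup_{y\in L}S(y)$. These elements $g$ therefore lie in finitely many cosets $Zg_i$. So $O$ is covered by the $Z$-translates of the compact set $\Omega_W\cap\bigcup_i g_iL$, which proves the claim.

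Let $B=e^\gamma|_W$. It commutes with $Z$ and satisfies $BC_W\subset C_W$. Lemmas 2(d) and 5 give $B^{-1}O\subset O$. Let $D$ be a Borel fundamental domain for $Z$ in $O$. Then $B^{-1}D$ is one for $Z$ in $B^{-1}O$, so
$$0<\mu_{\Omega_W}(B^{-1}D)\le\mu_{\Omega_W}(D)<\infty.$$
By (2.2), applied to the cone $C_W$, this forces $BC_W=C_W$.

It follows that $e^{-t\gamma}C_W\subset C$ for all integers $t\ge0$, and hence for all real $t\ge0$. The Bernstein argument in Lemma 2(d) used only that the backward orbit stays in $C$. It gives $C_W\subset K_\gamma$. ∎

For a subspace $W$ meeting $C$, put
$$T(W)=\{\gamma\in\Sigma:C\cap W\subset K_\gamma\}.$$
We have $T(W)\subset S(y)$ for every $y\in C\cap W$. So $T(W)$ is finite, and its size depends only on the $\Gamma$-orbit of $W$.

**Lemma 7.** *Let $x$ be critical, and let $W\ni x$ be a subspace preserved by $\overline S(x)$. If $S(x)\ne T(W)$, there are $y\in C\cap W$ and $\gamma\in S(x)\setminus T(W)$ such that*
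$$S(y)=T(W)\qquad\text{and}\qquad\gamma\in\overline S(y).$$

*Proof.* The elements of $\overline S(x)$ commute. Let $A$ be their sum, and put $x'=e^{-sA}x\in W$ for a small $s>0$. Then $x'$ is clean and satisfies (3.1). If $g\in\overline S(x')$, then
$$x=e^{s(A-g)}e^{sg}x'\in U_g$$
by Lemma 2(a) and (2.1). Hence $\overline S(x')=S(x')=S(x)$. Every $y_0$ near $x'$ is therefore clean and has $S(y_0)=S(x)$.

For $g\in S(x)\setminus T(W)$, Lemma 6 shows that $W\cap W_g$ is a proper subspace of $W$. Choose $y_0\in W$ near $x'$ and outside these finitely many subspaces. Then $\tau_g(y_0)<\infty$ for all $g\in S(x)\setminus T(W)$.

As long as $S(y_i)\ne T(W)$, choose $g\in S(y_i)\setminus T(W)$ and put
$$y_{i+1}=e^{-\tau_g(y_i)g}y_i.$$
By induction using Lemma 5, the time $\tau_g(y_i)$ is finite, $y_{i+1}$ is a clean point of $C\cap W$, and $S(y_{i+1})\subset S(y_i)$. By Lemma 2(b), $g\in\overline S(y_{i+1})\setminus S(y_{i+1})$. So the process stops. Take $y$ to be the last point and $\gamma$ the last element chosen. ∎

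**Proposition 8.** *The function $F$ is bounded on the set of critical points.*

*Proof.* We define families $\mathcal W_j$ of subspaces meeting $C$, each a finite union of $\Gamma$-orbits. Start with $\mathcal W_0=\{V\}$. Given $\mathcal W_j$, put
$$m_j=\max_{W\in\mathcal W_j}\#T(W)<\infty.$$
Let $\mathcal W_{j+1}$ consist of $V$ and all subspaces meeting $C$ of the form $\bigcap_{\gamma\in I}W_\gamma$, where $I\subset\overline S(y)$ for some $y$ with $\#S(y)\le m_j$. By Lemma 3, such points $y$ can be moved by $\Gamma$ into a fixed compact subset of $\Omega$. So $\mathcal W_{j+1}$ is a finite union of orbits.

Let $x$ be critical and put $W^0=V$. Suppose we have found
$$W^j=W_{\gamma_1}\cap\dots\cap W_{\gamma_j}\in\mathcal W_j,\qquad\gamma_i\in S(x).$$
This subspace contains $x$ and is preserved by the commuting set $\overline S(x)$. By Lemma 6, every $\gamma_i$ belongs to $T(W^j)$.

If $S(x)=T(W^j)$, then $F(x)\le m_j$. Otherwise Lemma 7 gives $y$ and $\gamma_{j+1}\in S(x)\setminus T(W^j)$ with $\#S(y)\le m_j$ and $\gamma_1,\dots,\gamma_{j+1}\in\overline S(y)$. Then $W^{j+1}=W^j\cap W_{\gamma_{j+1}}$ belongs to $\mathcal W_{j+1}$, and it is strictly smaller than $W^j$ by Lemma 6.

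The dimension can drop at most $n$ times. Hence $F(x)\le\max_{j\le n}m_j$. ∎

## 5. Proofs of Theorems A and B

*Proof of Theorem B.* By Lemma 3, $F$ attains its minimum at some $x$. By Lemma 4, $x$ is critical. Applying Lemma 7 with $W=V$ if necessary, we obtain $y$ with $S(y)=T(V)$.

If $\gamma\in T(V)$, then $\overline C$ is the direct sum of its intersections with the eigenspaces of $\gamma$. Indecomposability makes $\gamma$ a positive scalar, so $\gamma=1$, which is excluded from $\Sigma$. Thus $T(V)=\emptyset$ and $F(y)=0$. Lemma 3 gives the theorem with $c_n=v_n/N_n$. ∎

*Proof of Theorem A.* By Proposition 8, choose $m$ so that $\{F\ge m\}$ contains no critical point. Near each point of this set, Lemma 4 gives a smooth vector field $X_i$ with $X_iF\ge c_i>0$ in the sense of distributions.

Multiply these fields by nonnegative bump functions whose $\Gamma$-translates form a locally finite family and whose translated positivity sets cover $\{F\ge m\}$. Sum over all translates. This gives a smooth $\Gamma$-invariant vector field $X$ on $\Omega$ with $XF\ge h$, where $h$ is continuous, nonnegative, and positive on $\{F\ge m\}$.

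After multiplying $X$ and $h$ by a positive smooth invariant function, we may assume that $X$ has Hilbert norm at most $1$. Its flow $\Phi_t$ is then complete. For $t\ge0$,
$$F\circ\Phi_t-F\ge\int_0^t h\circ\Phi_s\,ds.$$
This holds as an inequality of distributions, and hence pointwise by continuity.

The continuous invariant function
$$\rho=F\circ\Phi_1-F+\max(0,m-F)$$
is therefore positive everywhere. Choose a smooth invariant function $F'$ with
$$|F'-F|<\tfrac13\min(1,\rho,\rho\circ\Phi_{-1}),$$
and put $f=\int_0^1F'\circ\Phi_t\,dt$. Then $f$ is smooth and invariant. Since $f\ge F-1$, its sublevel sets are compact modulo $\Gamma$. On $\{F\ge m\}$,
$$Xf=F'\circ\Phi_1-F'\ge\rho/3>0.$$

Choose $c$ larger than all values of $f$ on $\{F\le m\}$ and larger than $\min f$. Put $\Omega_0=\{f\le c\}$. The flow of $X/Xf$ gives an equivariant diffeomorphism $\partial\Omega_0\times[0,\infty)\to\{f\ge c\}$.

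In particular, $\Omega_0$ is a deformation retract of $\Omega$. So $\Gamma$ acts properly and cocompactly on a simply connected manifold with boundary, and is finitely presented. ∎

## 6. Irreducibility

Finite-index subgroups of $\Gamma$ also quasi-divide $\Omega$. Theorem C(1) therefore follows from the next proposition.

**Proposition 9.** *If $\Gamma$ preserves a subspace $0\ne W\ne V$, then $\Omega$ is decomposable.*

*Proof.* Let $k=\dim W$. For $(x,\xi)\in C\times C^*$ put
$$A=(x+W)\cap\overline C,\qquad B=(\xi+W^\perp)\cap\overline{C^*}.$$
For $(q,\eta)\in A\times B$ we have $(\eta-\xi)(q-x)=0$, so
$$\eta(q)=\xi(q)+\eta(x)-\xi(x).\tag{6.1}$$
The minimizers of $\eta(q)$ on $A\times B$ thus form a product $A_0\times B_0$. Here $A_0$ is the minimum set of $\xi$ on $A$, and $B_0$ is the minimum set of evaluation at $x$ on $B$. Both are nonempty, compact and convex.

The minimum is zero. Indeed, take $q\in A_0$. Since $x+W$ meets the interior of $\overline C$, the sum rule for normal cones [Ro, Corollary 23.8.1] gives $\eta\in\overline{C^*}$ with $\xi-\eta\in W^\perp$ and $\eta(q)=0$.

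Now let $q,\eta$ be the centroids of $A_0,B_0$. They are equivariant Borel functions of the cosets $\bar x\in V/W$ and $\bar\xi\in V^*/W^\perp=W^*$. Define
$$\Psi:C\times C^*\to C\times C^*,\qquad\Psi(x,\xi)=\Big(\frac{x+q}2,\ \xi+\eta\Big).$$
On cosets, $\Psi$ is the map $(\bar x,\bar\xi)\mapsto(\bar x,2\bar\xi)$, which has Jacobian $2^k$. On each fibre it is an affine injection with Jacobian $2^{-k}$. So $\Psi$ is injective and, by Fubini, preserves Lebesgue measure. It preserves the function $\xi(x)$, by (6.1) and $\eta(q)=0$. It also commutes with $\widehat\Gamma$.

By (2.3), the image of $\Psi$ has full measure. Consequently, for almost every pair of cosets,
$$\tfrac12(A+q)=A,\qquad\tfrac12(B+\eta)=B.$$
Here we use that a closed convex subset of full measure in $A$ or $B$ is the whole set. Thus $A$ and $B$ are cones with vertices $q$ and $\eta$. In particular, $A=q+(\overline C\cap W)$. These cones contain no lines, so their vertices are unique. Hence, almost everywhere, $q$ depends only on $\bar x$ and $\eta$ depends only on $\bar\xi$.

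By Fubini we can choose a basis $\bar\xi_1,\dots,\bar\xi_k$ of $W^*$ such that the corresponding vertices $\eta_1,\dots,\eta_k$ vanish on $q(\bar x)$ for almost every $\bar x$. The subspace $W'=\bigcap_i\ker\eta_i$ is a complement to $W$. For almost every $x\in C$, its components in $W'\oplus W$ are $q$ and $x-q$, and both lie in $\overline C$. By continuity, $\overline C=(\overline C\cap W')+(\overline C\cap W)$. ∎

## 7. Recurrence along radial flow lines

Fix a Euclidean structure on $V$, and let $\sigma$ be surface measure on $\partial C^*$. For almost every $\beta\in\partial C^*$ there is a unique inward unit normal $b=b(\beta)\in V$. It satisfies $b\in\overline C$ and $\beta(b)=0$. The maps $x\mapsto x+t\beta(x)b$ form a parabolic radial flow in the sense of [BCL].

The flow line through $x\in C$ leaves $C$ at
$$a(x,\beta)=x-sb\in\partial C,\qquad s=1/\|b\|_x.$$
The divergence theorem on $C^*$ gives
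$$\int_{\partial C^*}e^{-\beta(x)}\,b(\beta)\,d\sigma(\beta)=\varphi(x)\,x.\tag{7.1}$$
Let $\Pi$ be the closure of $\widehat\Gamma$ in $\operatorname{End}(V)$. Its elements are positive.

**Proposition 10.** *For almost every $(x,\beta)\in C\times\partial C^*$, some $\pi\in\Pi$ satisfies $\pi x=a(x,\beta)$. Moreover, almost every point of $\partial C$, for surface measure, belongs to $\bigcup_{\pi\in\Pi}\pi(C)$.*

*Proof.* Consider the measure
$$d\lambda=\|b(\beta)\|_x\,e^{-\beta(x)}\,dx\,d\sigma(\beta).$$
Under the dual action of $g\in\widehat\Gamma$, the vector area element $b\,d\sigma$ becomes $|\det g|^{-1}gb\,d\sigma$. Also $dx$ is multiplied by $|\det g|$, and $\|gb\|_{gx}=\|b\|_x$. So $\lambda$ is $\widehat\Gamma$-invariant.

We check that its quotient has finite mass. Given $x$, choose $\xi_0,\dots,\xi_n$ of maximal absolute determinant in the compact set $\{\xi\in\overline{C^*}:\xi(x)=1\}$. By Cramer's rule, every element of this set is a combination of the $\xi_i$ with coefficients in $[-1,1]$. Hence $\|v\|_x\le\sum_i\xi_i(v)$ for $v\in\overline C$. By (7.1), the projection of $\lambda$ to $C$ is at most $(n+1)\varphi\,dx$, which has finite mass modulo $\widehat\Gamma$.

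Now define
$$R(a+sb,\beta)=(a+\tfrac s2b,\beta).$$
This bijection commutes with $\widehat\Gamma$. It preserves $\lambda$, since on each half-line $a+\mathbb R_{>0}b$ the measure is a constant multiple of $ds/s$.

By Poincaré recurrence, for almost every $(x,\beta)$ there are $k_j\to\infty$, $g_j\in\widehat\Gamma$ and $y_j\to x$ with
$$g_jy_j=a+2^{-k_j}sb.$$
For large $j$ we have $g_jx\le2g_jy_j\le2x$, so $\|g_j\|_x\le2$. Any subsequential limit $\pi$ satisfies $\pi x=a$.

For the second assertion, call $\beta$ good if the first assertion holds for almost every $x$. By (7.1), the normals at good points span $V$. Choose a basis $b_0,\dots,b_n$ among them. The set $\{a\in\partial C:a+b_i\in C\}$ is the graph of a convex function over an open subset of $V/\mathbb Rb_i$. By Fubini, almost every point of this graph lies in some $\pi(C)$. These $n+1$ graphs cover all points of $\partial C$ with a unique supporting hyperplane, and so cover almost all of $\partial C$. ∎

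**Corollary 11.** *A closed $\Gamma$-invariant convex cone $K\subset\overline C$ with nonempty interior equals $\overline C$.*

*Proof.* Otherwise choose $y\in C\cap\partial K$ and a nonzero functional $\xi$ that is nonnegative on $K$ and vanishes at $y$. Apply (7.1) at an interior point of $K$. It shows that $\xi(b(\beta))>0$ for some good $\beta$. For $x\in K$ close to $y$,
$$\xi(a(x,\beta))=\xi(x)-\xi(b)/\|b\|_x<0.$$
These points $x$ form a set of positive measure. But for almost all of them $a(x,\beta)=\pi x\in K$, a contradiction. ∎

From now on $\Omega$ is indecomposable. We use the following result of Benoist [B1, Proposition 3.1]: an irreducible group preserving a properly convex domain contains a *proximal* element, meaning one with a single eigenvalue of largest modulus, counted with multiplicity.

**Lemma 12.** *If a finite-index subgroup of $\Gamma$ preserves a closed convex cone $K$ with nonempty interior, then $\overline C\subset K$ or $\overline C\subset-K$.*

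*Proof.* The subgroup is irreducible, so it contains a proximal element. Iterating its square on generic vectors shows that both $\overline C$ and $K$ contain a nonzero vector of its attracting eigenline. After changing the sign of $K$ if necessary, $\overline C\cap K\ne\{0\}$. By irreducibility this intersection spans $V$, so it has nonempty interior. Apply Corollary 11 to the subgroup. ∎

*Proof of Theorem C(2).* Let $\Omega'=\mathbb P(C')$ be an invariant properly convex domain. A subgroup of index at most two preserves $C'$. By Lemma 12 we may assume $C\subset C'$. Then $(C')^*\subset C^*$. The dual action has finite covolume by (2.3), so Corollary 11 gives $(C')^*=C^*$. ∎

## 8. Zariski density

We prove Theorem C(3). Assume that $\Omega$ is not homogeneous. Let $G$ be the identity component, in the Lie topology, of the real Zariski closure of $\Gamma$. Replace $\Gamma$ by its finite-index subgroup $\Gamma\cap G$.

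The group $G$ is irreducible, hence reductive. Since it contains a proximal element, Schur's lemma shows that its commutant is $\mathbb R$. Its determinants are $1$, so its centre is finite and $G$ is semisimple. Write $\mathfrak g$ for its Lie algebra and $G_{\mathbb C}$ for its complexification. We must show that $G=\mathrm{SL}(V)$.

### Step 1. The set $D=\{v\in V:\mathfrak gv+\mathbb Rv\ne V\}$ has dimension at most $n-1$

Every $G$-invariant homogeneous complex polynomial $P$ of positive degree vanishes on $\partial C$. To see this, let $a=\pi x\in\partial C$ with $x\in C$ and $\pi=\lim c_j\gamma_j\in\Pi$. The map $\pi$ is singular, since otherwise $\pi(C)$ would be an open subset of $\overline C$. Hence $c_j\to0$ and $P(a)=\lim c_j^{\deg P}P(x)=0$. Such points $a$ are dense in $\partial C$ by Proposition 10.

Suppose $G_{\mathbb C}\times\mathbb C^*$ had no open orbit in $V_{\mathbb C}$. By Rosenlicht's theorem it would have a nonconstant invariant rational function $P_1/P_2$, with $P_1,P_2$ coprime. A connected semisimple group has no nontrivial characters, so $P_1$ and $P_2$ would be $G$-invariant and homogeneous of the same positive degree. Both would vanish on the $n$-dimensional set $\partial C$, contradicting coprimality. So there is an open orbit. Its complement $D_{\mathbb C}$ is a proper subvariety whose set of real points is $D$.

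Suppose $D_{\mathbb C}$ had a hypersurface component. Its equation would be invariant and homogeneous. Taking real or imaginary parts gives a nonconstant real invariant homogeneous polynomial $P$. The connected group $G$ preserves each component of $\{P\ne0\}$. Since $P$ vanishes on $\partial C$, the set $\overline C$ is the closure of a union of these components. Hence $G\subset\operatorname{Aut}(\Omega)$. It has an open orbit in $\Omega$, which is also closed by properness. Then $\Omega$ is homogeneous, contrary to assumption.

So $D_{\mathbb C}$ has codimension at least two, as claimed.

### Step 2. Linear pieces in the boundary

Fix a Cartan subspace $\mathfrak a\subset\mathfrak g$ and a closed Weyl chamber $\mathfrak a^+$. For $H\in\mathfrak a$, let $E_H\subset V$ be the eigenspace of the largest eigenvalue of $H$. Call the subspaces $gE_H$, with $g\in G$, *top spaces*. They have the following four properties.

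(i) *Top spaces form finitely many compact $G$-orbits in the Grassmannians.* Each $E_H$ is a sum of weight spaces. For $H\in\mathfrak a^+$ it is preserved by the standard minimal parabolic subgroup $Q$.

(ii) *A nonzero intersection of two top spaces is a top space.* Take $H,H'\in\mathfrak a^+$. By the Bruhat decomposition, write $g^{-1}g'=pwp'$ with $p,p'\in Q$ and $w$ normalizing $\mathfrak a$. Then
$$gE_H\cap g'E_{H'}=gp\,(E_H\cap E_{wH'}).$$
If this is nonzero, it equals $gpE_{H+wH'}$.

(iii) *The stabilizer in $\mathfrak g$ of a top space acts irreducibly on it.* Split $\mathfrak g=\mathfrak g_-\oplus\mathfrak g_0\oplus\mathfrak g_+$ by the signs of the eigenvalues of $\operatorname{ad}H$. The algebra $\mathfrak g_0\oplus\mathfrak g_+$ preserves $E_H$. If it preserves a nonzero $E'\subset E_H$, then $V=U(\mathfrak g_-)E'$ by irreducibility and the Poincaré–Birkhoff–Witt theorem. Comparing top eigenspaces gives $E'=E_H$.

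(iv) *The image of a nonzero $\pi\in\Pi$ is a top space.* By the Cartan decomposition, $\pi=\lim c_jk_je^{H_j}k_j'$, where $H_j\in\mathfrak a^+$ and $k_j,k_j'$ converge in a maximal compact subgroup. Pass to a subsequence along which each simple root is either bounded or tends to infinity. Choose $H\in\mathfrak a^+$ on which exactly the bounded simple roots vanish. Every weight is the highest weight minus a nonnegative combination of simple roots. So $\lim c_je^{H_j}$ has image $E_H$.

Since $V=E_0$ is a top space, (ii) shows that every $a\ne0$ lies in a smallest top space $E(a)$. By Proposition 10, almost every $a\in\partial C$ lies in some $\pi(C)$. This set is relatively open in $\operatorname{im}\pi$, and $\operatorname{im}\pi\supset E(a)$ by (iv). Hence a neighbourhood of $a$ in $E(a)$ lies in $\overline C$. A supporting functional at $a$ must vanish on this neighbourhood. Thus, for some $r>0$,
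$$\{v\in E(a):|v-a|<r\}\subset\partial C.\tag{8.1}$$

### Step 3. Some top space is a line not contained in $D$

By Steps 1 and 2, there are $r>0$ and a set $Y\subset\partial C\setminus D$ of positive outer surface measure with three properties:

- Every point of $Y$ has a unique supporting hyperplane.
- Every point of $Y$ satisfies (8.1) with this $r$.
- The spaces $E(a)$, for $a\in Y$, lie in one $G$-orbit.

Write $\partial C$ locally as the graph of a convex function, and choose an outer density point $a\in Y$. Let $\ker\eta$ be its supporting hyperplane. Then every vector of $\ker\eta$ is a limit of quotients $(a_k-a)/t_k$ with $a_k\in Y$ and $t_k\downarrow0$.

Put $E=E(a)$, so that $E\subset\ker\eta$. Let $\mathfrak m$ be a complement in $\mathfrak g$ to the stabilizer of $E$. The map $X\mapsto e^XE$ is a chart of the orbit $GE$ near $0\in\mathfrak m$. Define
$$\Theta:\mathfrak m\times E\to V,\qquad\Theta(X,v)=e^Xv.$$
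Since $a\notin D$, this is a submersion at $(0,a)$. If $\Theta(X,v)=a$, then $e^XE=E$ by minimality of $E(a)$. So $(0,a)$ is isolated in its fibre. Therefore $\Theta$ is a local diffeomorphism there, and
$$\dim\mathfrak m+\dim E=n+1.$$

Let $\mathfrak m'=\{X\in\mathfrak m:\eta(XE)=0\}$. We claim that
$$\ker\eta\subset\mathfrak m'a+E.\tag{8.2}$$
Take $w=\lim(a_k-a)/t_k$ as above. By (i), every subsequential limit of $E(a_k)$ is a top space of dimension $\dim E$ containing $a$. So $E(a_k)\to E$. Write $E(a_k)=e^{X_k}E$ and $a_k=\Theta(X_k,v_k)$, with $(X_k,v_k)\to(0,a)$. Since $\Theta$ is a local diffeomorphism, $X_k/t_k$ converges to some $X\in\mathfrak m$, and $w\in Xa+E$.

Let $v\in E$ with $|v-a|<r/2$. Any supporting functional at $v$ vanishes on $E$, and hence at $a$. So $\ker\eta$ is the unique supporting hyperplane at $v$, and is the tangent space of $\partial C$ there. By (8.1) for $a_k$, we have $e^{X_k}v\in\partial C$ for large $k$. Consequently
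$$Xv=\lim\frac{e^{X_k}v-v}{t_k}\in\ker\eta.$$
These vectors $v$ span $E$, so $X\in\mathfrak m'$. This proves (8.2).

Counting dimensions in (8.2) shows that $\mathfrak m=\mathfrak m'+\mathbb RX_0$ for some $X_0$. Define a linear form on $E$ by $l(v)=\eta(X_0v)$. If $l(v)=0$, then $\mathfrak gv+\mathbb Rv\subset\ker\eta$, so $v\in D$. In particular, $l(a)\ne0$.

Thus $\ker l$ is a hyperplane of $E$ contained in the proper algebraic subset $D\cap E$. This subset is invariant under the stabilizer of $E$, and it contains only finitely many hyperplanes. So the identity component of the stabilizer preserves $\ker l$. By (iii), $\ker l=0$. Hence $E=\mathbb Ra$.

### Step 4. Conclusion

The orbit $G_{\mathbb C}[a]\subset\mathbb P(V_{\mathbb C})$ is open because $a\notin D$. It is compact because the stabilizer of a top space contains a parabolic subgroup. So $G_{\mathbb C}$ is transitive on $\mathbb P(V_{\mathbb C})$.

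A connected algebraic subgroup of $\mathrm{SL}(V_{\mathbb C})$ that is transitive on $\mathbb P(V_{\mathbb C})$ is either $\mathrm{SL}(V_{\mathbb C})$ or the group of a symplectic form (see [On]). In the second case, taking real or imaginary parts gives a nonzero $G$-invariant real alternating form $\omega$. It is nondegenerate by irreducibility. The cone
$$K=\{v\in V:\omega(v,w)\ge0\text{ for all }w\in\overline C\}$$
is $\Gamma$-invariant and has nonempty interior. By Lemma 12, either $\omega\ge0$ or $\omega\le0$ on $C\times C$. Antisymmetry then forces $\omega=0$, a contradiction. Therefore $G=\mathrm{SL}(V)$. ∎
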